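\documentclass[11pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[round,authoryear]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\mus}{\mu^{\star}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\osc}{osc}

\title{Second-order floodgate: optimal inference for model-free variable importance}
\author{Claude}
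\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
When the covariate distribution is known, one can give a lower confidence bound for the importance of a covariate that is valid whatever the regression function is. We determine how tight such a bound can be. The estimand is the minimum mean squared error (mMSE) gap of a bounded response. We study \emph{second-order floodgate}, which replaces the working regression function of Zhang and Janson's floodgate by a learned linear smoother, and prove that it is minimax optimal, up to logarithmic factors, over \emph{every} uniformly bounded convex class of regression functions and under every covariate distribution. We also give a formula for the optimal half-width in terms of the $L_2$ geometry of the class. No smoothness, symmetry or entropy condition is needed. In particular, we obtain a necessary and sufficient condition for nearly root-$n$ model-free inference. For monotone regression in $d\ge3$ dimensions, the optimal half-width is $n^{-(2d+1)/(d(d+2))}$ up to logarithms. This is polynomially better than what can be reached with a working regression function or with a smoother fixed in advance.
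\end{abstract}

\section{Introduction}
\subsection{Problem Statement}
The importance of a covariate $X$ for a response $Y$, given other covariates $Z$, can be measured by the mMSE gap
\[
\I^2=\E\big[(\E[Y\mid X,Z]-\E[Y\mid Z])^2\big].
\]
\citet{ZJ} introduced \emph{floodgate}, a lower confidence bound (LCB) for $\I$ whose validity needs no model for the regression function $\mus(x,z)=\E[Y\mid X=x,Z=z]$. Structure in $\mus$ affects only accuracy: the bound falls short of $\I$ by about the mean squared error of a fitted regression function, plus $n^{-1/2}$.

That describes one procedure, and leaves open what the best procedure can do. An analyst may expect $\mus$ to be monotone, or of bounded variation, or an average of trees, and still want coverage if the expectation is wrong. Such a class is usually convex, but it need not have a basis in which the classical theory of quadratic functionals applies. We therefore ask: {\bf for a given class of regression functions, how tight can a model-free confidence bound for variable importance be, and what kind of procedure attains that limit?}

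\subsection{Our contribution}
We answer both parts for every uniformly bounded convex class, up to logarithmic factors, when the covariate distribution is known and $Y$ is bounded.
\setlength{\leftmargini}{3cm}
\begin{itemize}
\item[{\bf (Validity)}] Any linear smoother $A$ learned from independent data yields an LCB with finite-sample coverage under every regression function. Its half-width is governed by the squared \emph{bias} of $A$ plus $\|A\|_{\HS}/n$.
\item[{\bf (Optimality)}] If any valid LCB, of whatever form, has half-width $\delta$ on a convex class, then a smoother can be learned for which this sum is at most $\delta$ times a power of $\log n$. This is the main result (Theorem~\ref{thm:main}).
\item[{\bf (Geometry)}] The optimal half-width is given by a modulus built from the covariance operators of those priors on the class that satisfy a Poincar\'e inequality.
\item[{\bf (New rates)}] For monotone regression in dimension $d\ge3$ the optimal exponent is $(2d+1)/(d(d+2))$. For $d=3$ it is $7/15$, against $1/3$ for floodgate.
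\end{itemize}
\setlength{\leftmargini}{1cm}

Section~\ref{sec:method} presents the procedure, the main theorem and the two propositions behind it. Section~\ref{sec:ext} treats nonconvex classes and unlabeled data, Section~\ref{sec:mono} monotone regression, and Section~\ref{sec:disc} limitations. The proofs are in the appendix.

\subsection{Related work}
Inference for the mMSE gap under rate conditions on regression estimators is developed by \citet{W23}. \citet{ZJ} remove those conditions for lower bounds by using the model-X assumption of \citet{CFJL}. If only a bound on the error of a pilot estimator is available, first-order methods are minimax \citep{BKW}, although second-order estimators can dominate them \citep{LMR26}. Our question concerns all procedures and an arbitrary convex class.

Second-order U-statistics are a classical tool for quadratic functionals \citep{BR88,L96,RLTV}. They can estimate explained variance when the regression cannot be learned \citep{KV}. The closest procedure to ours is that of \citet{LMR20}, who use such statistics, with a chosen basis, for nearly assumption-free one-sided inference about the expected conditional variance. Algorithm~\ref{alg} is a variant of their idea. What is new here is the converse, that procedures of this form cannot be beaten on any convex class.

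Minimax rates for quadratic functionals are known for smoothness classes, for quadratically convex orthosymmetric sets, and for $\ell_p$ bodies and sparsity classes \citep{DN90,BM95,CL05,CCT}. Recent general results on the related testing problem also assume orthosymmetry \citep{LN,JP}. The lower bounds there randomize coordinates in a fixed basis. For \emph{linear} functionals there is a theory for all convex classes \citep{DL91}. We are not aware of a counterpart for confidence bounds on a quadratic functional.

The proofs draw on several earlier ideas. Decomposing a measure into concentrated pieces at a small information cost is the theme of \citet{A18}, \citet{E20} and \citet{EM22}. Our decomposition solves an information bottleneck problem \citep{TPB}, and we use the convex envelope description of strong data processing from \citet{AGKN}. The additional point we need is that the decomposition can be \emph{produced from data}. Our comparison of priors uses a cumulant expansion in the spirit of \citet{B86}. Its remainder is controlled by iterating a Poincar\'e inequality, as for the Stein kernels of \citet{CFP} and \citet{F18}. Moment matching for lower bounds goes back at least to \citet{LNS}, and our use of antichains follows \citet{HWCS}.

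\subsection{Notation}
Let $W=(X,Z)$ take values in a standard Borel space and have known law $P_W$. We write $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and inner product of $L_2(P_W)$. The map $\Pi f=f-\E[f(W)\mid Z]$ is an orthogonal projection. Put $\I(f)=\|\Pi f\|$, so that $\I=\I(\mus)$. Operator and Hilbert--Schmidt norms are $\|\cdot\|_\op$ and $\|\cdot\|_\HS$; the latter is also used for tensors. Mutual information is $\MI$. The level $\alpha\in(0,1/2)$ is fixed, and $c,C$ denote positive constants depending only on $\alpha$ (and on $d$ in the monotone example). The sample has size $2n$, with $n\ge2$, and throughout
\[
k=\lceil4\log_2n\rceil .
\]

\section{Methodology}\label{sec:method}
\subsection{Measuring the accuracy of a model-free bound}
Let $\mathcal P$ be the set of all laws of $(W,Y)$ with $W\sim P_W$ and $|Y|\le1$. A \emph{class} is a nonempty set $\F$ of functions with $|f|\le1/2$. We write $\mathcal P(\F)$ for the laws in $\mathcal P$ with $\mus\in\F$, and $R=\sup_{f\in\F}\I(f)$.

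\begin{definition}[Optimal half-width]
A possibly randomized statistic $L\ge0$ of $2n$ i.i.d.\ observations is \emph{valid} if $\PP_P(L\le\I)\ge1-\alpha$ for all $P\in\mathcal P$. It has \emph{half-width} $\delta$ on $\F$ if $\PP_P(\I^2-L^2\le\delta)\ge1-\alpha$ for all $P\in\mathcal P(\F)$. The infimum of $\delta$ over valid $L$ is denoted by $w_n(\F)$.
\end{definition}

Thus $\F$ enters the accuracy requirement but not the coverage requirement. We work on the squared scale, which agrees with the scale of $\I$ up to constants when $\I$ is bounded away from zero. We assume throughout that $R\ge n^{-1/2}$, since otherwise $L=0$ already has half-width $1/n$.

\subsection{Second-order floodgate}\label{sec:proc}
A \emph{smoother} is a Hilbert--Schmidt operator $A$ on $L_2(P_W)$ with $A=\Pi A$ and $\|A\|_\op\le1$. We use $A\mus$ as the working regression function. Although $A\mus$ is unknown, with $M_A=A+A^*-A^*A$ we have
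\begin{equation}\label{eq:gate}
\ip{\mus}{M_A\mus}=\I^2-\|\Pi\mus-A\mus\|^2\le\I^2,
\end{equation}
and the left side has an unbiased estimator. If $A$ projects onto the line spanned by $\Pi\mu$, then \eqref{eq:gate} is the square of the floodgate functional of \citet{ZJ} at the working function $\mu$. So floodgate corresponds to smoothers of rank one.

\begin{algorithm}[h]
\caption{Second-order floodgate}\label{alg}
\begin{algorithmic}
\REQUIRE Data $\{(W_i,Y_i)\}_{i=1}^n$, the law $P_W$, a smoother $A$ chosen independently of these data, and $\alpha$.
\STATE Let $m_A$ be the integral kernel of $M_A$ and $\kappa=\alpha^{-1/2}$. Compute
\[
U=\frac1{n(n-1)}\sum_{i\ne j}Y_iY_j\,m_A(W_i,W_j),\qquad
\tilde U=U-\frac{6\kappa\|A\|_\HS+3\kappa^2}{n}.
\]
\ENSURE The bound $L(A)=\big((\tilde U_+)^{1/2}-\kappa/\sqrt n\big)_+$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Validity and accuracy]\label{thm:valid}
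For every smoother $A$ and every $P\in\mathcal P$, with probability at least $1-\alpha$,
\[
0\le\I^2-L(A)^2\le2\|\Pi\mus-A\mus\|^2+\frac{12\kappa\|A\|_\HS}{n}+\frac{4\kappa\I}{\sqrt n}+\frac{8\kappa^2}{n}.
\]
\end{theorem}

See Appendix~\ref{app:valid} for the proof. The number $\|A\|_\HS^2$ is the degrees of freedom of the smoother. Estimating $A\mus$ and passing the estimate to floodgate would incur a variance term $\|A\|_\HS^2/n$ in place of $\|A\|_\HS/n$.

\subsection{Optimality over every convex class}\label{sec:opt}
A \emph{learner} $\hat A$ is a possibly randomized map from the other $n$ observations to smoothers. Theorem~\ref{thm:valid} suggests the benchmark
\begin{equation}\label{eq:r}
r_n(\F)=\inf_{\hat A}\sup_{P\in\mathcal P(\F)}\E_P\Big[\|\Pi\mus-\hat A\mus\|^2+\frac{\|\hat A\|_\HS}{n}\Big].
\end{equation}
A second benchmark makes no reference to data. By a \emph{prior} we always mean a finitely supported probability measure on functions. Derivatives in the next definition are taken in the linear span of its support.

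\begin{definition}[Poincar\'e prior]
A prior $\nu$ is \emph{$\sigma$-Poincar\'e} if every polynomial $p$ on the span of its support satisfies
\begin{equation}\label{eq:poinc}
\Var_\nu p(\theta)\le\sum_{j\ge1}\frac{\sigma^{2j}}{j!}\,\E_\nu\|\nabla^jp(\theta)\|_\HS^2 .
\end{equation}
\end{definition}

The term $j=1$ alone gives the usual Poincar\'e inequality, and the other terms make room for discrete priors. Let $\Sigma_\nu$ be the covariance operator of $\nu$, and define
\begin{equation}\label{eq:omega}
\tau_\lambda(\Sigma)=\lambda\tr\big(\Pi\,\Sigma(\Sigma+\lambda)^{-1}\big),\qquad
\omega_n(\F)=\inf_{\lambda>0}\Big\{\frac1{\lambda n^2}+\sup_\nu\tau_\lambda(\Sigma_\nu)\Big\},
\end{equation}
where the supremum is over $n^{-1/2}$-Poincar\'e priors on $\F$.

\begin{theorem}[Optimality of second-order floodgate]\label{thm:main}
For every $P_W$ and every convex class $\F$, Algorithm~\ref{alg} at level $\alpha/2$, with a suitable learner, has half-width at most $C\{r_n(\F)+R/\sqrt n\}$ on $\F$. Moreover, each of the three numbers
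\[
w_n(\F),\qquad r_n(\F)+\frac R{\sqrt n},\qquad\omega_n(\F)+\frac R{\sqrt n}
\]
is at most $C\log^9n$ times each of the other two.
\end{theorem}

The proof is in Appendix~\ref{app:main}. Since $C$ depends only on $\alpha$, the class, the covariate law and the dimensions of $X$ and $Z$ may all vary with $n$. Taking $Z$ constant covers the explained variance $\Var(\E[Y\mid X])$. The following is an immediate consequence; $\tilde O$ hides powers of $\log n$.

\begin{corollary}[When root-$n$ inference is possible]
For a convex class, $w_n(\F)=\tilde O(n^{-1/2})$ if and only if there are learners for which, uniformly over $\mathcal P(\F)$,
\[
\E\|\Pi\mus-\hat A\mus\|^2=\tilde O(n^{-1/2})\qquad\text{and}\qquad\E\|\hat A\|_\HS=\tilde O(n^{1/2}).
\]
\end{corollary}

The familiar sufficient condition asks that the regression be \emph{estimated} to within $n^{-1/4}$. The necessary and sufficient condition asks only that it be \emph{approximated} to within $n^{-1/4}$ by a learned smoother with about $n$ degrees of freedom.

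\subsection{Why no other procedure can do better}\label{sec:why}
For $|\theta|\le1$, a \emph{binary observation from $\theta$} is a pair $O=(W,Y)$ with $W\sim P_W$, $Y\in\{-1,1\}$ and $\E[Y\mid W]=\theta(W)$. The first step says that data can reduce any prior to a nearly Poincar\'e one.

\begin{proposition}[Reduction to Poincar\'e priors]\label{prop:pin}
There is an absolute constant $C_0\ge1$ such that the following holds, with $\sigma_n^2=C_0k^3/n$, for all $n\ge C$. Let $\theta$ be drawn from any prior on functions bounded by $1/2$. There are a finite-valued randomized statistic $T$ of $n$ binary observations from $\theta$, and a further finite-valued random variable $S$, such that
\begin{enumerate}
\item[(a)] every conditional law of $\theta$ given $(T,S)$ is $\sigma_n$-Poincar\'e;
\item[(b)] $\MI(\theta;S\mid T)\le n^{-2}$.
\end{enumerate}
\end{proposition}

The second step says that an accurate bound restricts the covariance of every Poincar\'e prior. Write $\F^{(m)}$ for the set of convex combinations of $m$ elements of $\F$.

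\begin{proposition}[Accuracy limits covariance]\label{prop:cov}
Let $\F$ be any class, $w=w_n(\F^{(k+1)})$ and $n\ge C$. For every $\sigma_n$-Poincar\'e prior $\nu$ on $\F$ and every $\lambda>0$,
\[
\tau_\lambda(\Sigma_\nu)\le C\big(w\log^9n+\lambda n^2w^2\log^2n\big).
\]
\end{proposition}

These are proved in Appendices~\ref{app:pin} and~\ref{app:cov}. For the second, we average independent draws from $\nu$ and vary the weights so that, among the first $k$ cumulants, only the second changes. Gaussian noise makes up the lost covariance, and we show that the data cannot detect the exchange. A bound that is accurate on $\F^{(k+1)}$ must therefore also be accurate under a Gaussian prior, even one that lies outside the class. For Gaussian priors a direct lower bound is available.

The two steps fit together because $\tau_\lambda$ is the optimal value of a ridge regression of $\Pi\theta$ on $\theta$. The learner computes that ridge regression under the law of $\theta$ given $T$.

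\section{Extensions}\label{sec:ext}
\subsection{Beyond convex classes}
Convexity is needed only for averages of logarithmically many functions.

\begin{theorem}[Arbitrary classes]\label{thm:any}
For every class $\F$,
\[
c\,w_n(\F)\le r_n(\F)+R/\sqrt n\le C\log^9n\cdot w_n(\F^{(k+1)}).
\]
\end{theorem}

The proof is in Appendix~\ref{app:main}. If $\F$ consists of functions of sparsity $s$, matrices of rank $s$ or one-hidden-layer networks of width $s$, then passing to $\F^{(k+1)}$ multiplies $s$ by at most $k+1=O(\log n)$.

\subsection{Replacing knowledge of $P_Z$ by unlabeled data}
Floodgate needs only $P_{X\mid Z}$. Our lower bounds apply a fortiori in that setting, and unlabeled draws of $Z$ restore the validity of Algorithm~\ref{alg}. Pool them, in random order, with the $n$ values of $Z$ used for inference, to get $m\ge n^2/\alpha$ values. Run the algorithm with $P_Z$ replaced by the empirical law of the pool, using a smoother for that law chosen from the pool and the training data. Given the pool, the inference sample is drawn without replacement, so it is within total variation $n^2/(2m)\le\alpha/2$ of an i.i.d.\ sample. The squared gap under the empirical law is a mean of $m$ i.i.d.\ variables in $[0,1]$ with expectation $\I^2$. By Chebyshev's inequality it exceeds $\I^2+1/n$ with probability at most $\alpha/4$. Hence $(L^2-1/n)_+^{1/2}$ has coverage at least $1-2\alpha$.

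\section{Application to monotone regression}\label{sec:mono}
Let $W$ be uniform on $[0,1]^d$ with $d\ge3$. Let $X$ be its first coordinate and $Z$ the rest. Let $\F_{\rm mon}$ consist of all functions into $[-1/2,1/2]$ that are nondecreasing in each coordinate.

\begin{theorem}[Optimal half-width under monotonicity]\label{thm:mono}
With $\delta_n=n^{-(2d+1)/(d(d+2))}$,
\[
c\,\delta_n/\log^9n\le w_n(\F_{\rm mon})\le C\delta_n\log n.
\]
In contrast, the infimum in \eqref{eq:r} is at least $cn^{-2/(d+2)}$ over smoothers fixed in advance, and at least $cn^{-1/d}$ over learned smoothers of rank one.
\end{theorem}

The proof is in Appendix~\ref{app:mono}, and the learner there is explicit. It uses the training data to locate coarsely where $\mus$ may rise steeply, and keeps fine Haar wavelets only in those places. At the finest scales there are far too few observations to estimate the individual coefficients, but their total energy can still be certified. The theorem also shows that root-$n$ accuracy is impossible already for $d=3$.

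\section{Discussion}\label{sec:disc}
On a convex class, finding a tight model-free bound for the mMSE gap is the same problem, up to logarithms, as learning a linear smoother with small bias and moderate degrees of freedom. Three limitations suggest further work.
\begin{itemize}
\item The general learner comes from a minimax argument and need not be efficiently computable. We have not optimized the factor $\log^9n$ or the constants in Algorithm~\ref{alg}.
\item The optimality theorem assumes that $P_W$ is known. An unknown rough design can change minimax exponents in related problems \citep{AP26}, and we do not characterize that case.
\item The argument uses the quadratic form of the mMSE gap. We do not know the analogue for other importance measures, such as conditional mutual information.
\end{itemize}

\appendix
\section{Proofs for main text}
A binary observation from $\theta$ has density $1+y\theta(w)$ with respect to the product of $P_W$ and the uniform law on $\{-1,1\}$. We write $\E_\theta$ for expectation under i.i.d.\ such observations, and $O^t=(O_1,\dots,O_t)$.

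\subsection{Proof of Theorem~\ref{thm:valid}}\label{app:valid}
Put $\beta=\|\Pi\mus-A\mus\|$. By \eqref{eq:gate}, $\E U=\I^2-\beta^2$. Since $M_A\mus=A\mus+A^*(\Pi\mus-A\mus)$, we have $\|M_A\mus\|\le\I+2\beta$. Also $\|M_A\|_\HS\le3\|A\|_\HS$. Hoeffding's variance formula and $|Y|\le1$ give $\Var U\le4\|M_A\mus\|^2/n+4\|M_A\|_\HS^2/n^2$. By Chebyshev's inequality, with probability at least $1-\alpha$,
\[
|U-\I^2+\beta^2|\le\frac{2\kappa(\I+2\beta)}{\sqrt n}+\frac{6\kappa\|A\|_\HS}n
\le\beta^2+\frac{2\kappa\I}{\sqrt n}+\frac{6\kappa\|A\|_\HS+4\kappa^2}n .
\]
On this event $\tilde U\le(\I+\kappa/\sqrt n)^2$, so $L(A)\le\I$. On the same event,
\[
\I^2-2\beta^2-\frac{2\kappa\I}{\sqrt n}-\frac{12\kappa\|A\|_\HS+7\kappa^2}n\le\tilde U\le\Big(L(A)+\frac\kappa{\sqrt n}\Big)^2\le L(A)^2+\frac{2\kappa\I}{\sqrt n}+\frac{\kappa^2}n,
\]
which is the upper bound. \qed

\subsection{Proof of Proposition~\ref{prop:pin}}\label{app:pin}
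Set $\ell=\lfloor n/(320^2k^3)\rfloor$ and $b=(320k)^2\ell$, so that $kb\le n$. We take $n$ large enough that $\ell\ge4$.

\paragraph{Step 1: a potential.}
Let $\theta\sim\rho$, where $\rho$ is any law on the finite support of the given prior. For a finite-valued $S$ jointly distributed with $\theta$, define
\[
J(S)=\frac1\ell\sum_{t=1}^\ell\MI(S;O'^{\,t}),\qquad
\Gamma_K(\rho)=\sup_S\{KJ(S)-\MI(\theta;S)\}\ge0 .
\]
Here $O'_1,O'_2,\dots$ are \emph{fresh} binary observations from $\theta$, independent of everything else given $\theta$. Let $\rho_S$ be the conditional law of $\theta$ given $S$. Let $\Psi_K(\rho)=KJ(\theta)-H(\rho)$, where $H$ is Shannon entropy. The chain rule gives
\[
KJ(S)-\MI(\theta;S)=\Psi_K(\rho)-\E\Psi_K(\rho_S).
\]
Hence $\Gamma_K=\Psi_K-\breve\Psi_K$, where $\breve\Psi_K$ is the lower convex envelope. As $\Psi_K$ is continuous on a simplex, Carath\'eodory's theorem shows that the supremum is attained. Call a maximizer \emph{$K$-optimal}.

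A $K$-optimal $S$ has three properties. First, $\Gamma_K(\rho_S)=0$ almost surely, since otherwise $S$ could be improved by refining it. Second, $KJ(S)\ge\MI(\theta;S)$, so for $\eta>0$ we have $\Gamma_{K+\eta}(\rho)\ge\eta J(S)$ and
\begin{equation}\label{eq:cost}
\MI(\theta;S)\le(K/\eta)\,\Gamma_{K+\eta}(\rho).
\end{equation}
Third, if $T$ is finite-valued with $\MI(\theta;T)\le\MI(\theta;S)$, then Jensen's inequality for $\breve\Psi_K$ gives
\begin{equation}\label{eq:left}
\E\Gamma_K(\rho_T)\le\E\Psi_K(\rho_T)-\E\Psi_K(\rho_S)\le K\{J(S)-J(T)\}.
\end{equation}

\paragraph{Step 2: imitating $S$ from data.}
\begin{lemma}\label{lem:imitate}
Let $O^b$ be binary observations from $\theta$, independent of $S$ given $\theta$. Using only $O^b$, draw $T$ from the conditional law of $S$ given $O^b$. With $I=\MI(\theta;S)$, we have $\MI(\theta;T)\le I$ and $J(S)-J(T)\le10\sqrt{\ell/b}\,I$.
\end{lemma}
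\begin{proof}
The pairs $(T,O^b)$ and $(S,O^b)$ have the same law, and $T$ is independent of $\theta$ given $O^b$. Therefore
\begin{equation}\label{eq:budget}
\MI(T;\theta)+\MI(T;O^b\mid\theta)=\MI(T;O^b)=\MI(S;O^b)\le I .
\end{equation}
The numbers $e_i=\MI(T;O_{i+1}\mid\theta,O^i)=\MI(T,O^i;O_{i+1}\mid\theta)$, for $0\le i<b$, sum to at most $I$. They are nondecreasing, because $O^b$ is exchangeable given $(\theta,T)$. Hence $e_i\le2I/b$ for $i<\ell$.

Fix $i,j\ge0$ with $i+j<\ell$, and put $\mathcal G=(O^i,O'^{\,j})$. We compare
\[
d_{ij}=\MI(T;O_{i+1}\mid\mathcal G)\qquad\text{and}\qquad d'_{ij}=\MI(T;O'_{j+1}\mid\mathcal G).
\]
Given $\mathcal G$, the observations $O_{i+1}$ and $O'_{j+1}$ have the same density $p_0$. Let $p$ and $p'$ be their respective densities given $(T,\mathcal G)$. Then $d_{ij}=\E\KL(p\|p_0)$ and $d'_{ij}=\E\KL(p'\|p_0)$. Conditioning further on $\theta$ and using joint convexity of $\KL$ gives $\E\KL(p\|p')\le e_i$.

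Both $p_0$ and $p'$ are mixtures of the densities $1+y\theta(w)$, so they take values in $[1/2,3/2]$. Thus $g=\log(p'/p_0)$ satisfies $|g|\le\log3$, and
\[
\KL(p'\|p_0)=\E_{p'}[e^{-g}-1+g]\ge\E_{p'}[g^2]/6 .
\]
For $0<a\le1/2$, the Donsker--Varadhan inequality and the bound $e^x\le1+x+x^2$ on $[-1,1]$ give
\[
\E_pg\le a^{-1}\{\KL(p\|p')+\log\E_{p'}e^{ag}\}\le a^{-1}\KL(p\|p')+(1+6a)\KL(p'\|p_0).
\]
Since $\KL(p\|p_0)=\KL(p\|p')+\E_pg$, we obtain
\[
d_{ij}-d'_{ij}\le6a\,d'_{ij}+4I/(ab).
\]
Replacing fresh observations by training observations one at a time shows that
\[
\MI(T;O^t)-\MI(T;O'^{\,t})=\sum_{i+j=t-1}(d_{ij}-d'_{ij}).
\]
Also $\MI(T;O^t)=\MI(S;O'^{\,t})$. For each $i$, the chain rule, data processing and \eqref{eq:budget} give $\sum_jd'_{ij}\le\MI(T;O^b)\le I$. Averaging over $t\le\ell$ yields $J(S)-J(T)\le\{6a+4\ell/(ab)\}I$. Take $a=\sqrt{\ell/b}$.
\end{proof}

\paragraph{Step 3: iteration.}
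Let $K\in[3,4]$, let $S$ be $K$-optimal, and let $T$ be as in Lemma~\ref{lem:imitate}. By \eqref{eq:left}, the lemma, and \eqref{eq:cost} with $\eta=1/k$,
\[
\E\Gamma_K(\rho_T)\le10K^2k\sqrt{\ell/b}\;\Gamma_{K+1/k}(\rho)\le\tfrac12\Gamma_{K+1/k}(\rho).
\]
Start from the given prior $\pi$ and apply this $k$ times, with $K=4-1/k,\,4-2/k,\dots,3$. Each stage uses a new block of $b$ observations, and takes $\rho$ to be the law of $\theta$ given the earlier outputs. From now on let $T$ be the list of all $k$ outputs.

We have $\Gamma_4(\pi)\le4\ell\log2\le4n$, so $\E\Gamma_3(\pi_T)\le4n2^{-k}\le4n^{-3}$. Given $T$, let $S$ be $2$-optimal for $\pi_T$. By \eqref{eq:cost}, $\MI(\theta;S\mid T)\le8n^{-3}\le n^{-2}$, which is (b). Every conditional law $\nu$ of $\theta$ given $(T,S)$ has $\Gamma_2(\nu)=0$.

\paragraph{Step 4: the Poincar\'e inequality.}
Suppose $\Gamma_2(\nu)=0$. Let $p$ be a polynomial, centered under $\nu$. Apply the inequality $2J(S')\le\MI(\theta;S')$ to a random sign $S'$ with $\E[S'\mid\theta]=a\,p(\theta)$, divide by $a^2/2$, and let $a\to0$. This gives
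\[
\frac1\ell\sum_{t=1}^\ell\Var\big(\E[p(\theta)\mid O^t]\big)\le\frac12\Var_\nu p .
\]
So the Bayes risks $v_t=\E\Var(p(\theta)\mid O^t)$ have average at least $\Var_\nu p/2$. They are nonincreasing and at most $\Var_\nu p$. Hence $v_{t_0}\ge\Var_\nu p/3$ for $t_0=\lfloor\ell/4\rfloor$. A Poisson sample size with mean $m=t_0/2$ is at most $t_0$ with probability at least $1/2$. Every estimator of $p(\theta)$ from such a sample therefore has Bayes risk at least $\Var_\nu p/6$.

For $u$ in the span of the support, let $\mathcal E_u=\prod_i\{1+Y_iu(W_i)/m\}$, the product being over the Poisson sample. Since $Y_i^2=1$,
\[
\E_\theta\mathcal E_u=e^{\ip u\theta},\qquad\E_\theta\mathcal E_u\mathcal E_v=e^{\ip{u+v}\theta+\ip uv/m}.
\]
In orthonormal coordinates put $\hat p=p(\partial_u)\mathcal E_u|_{u=0}$. Differentiating these identities, after expanding $e^{\ip uv/m}$, gives
\[
\E_\theta\hat p=p(\theta),\qquad\Var_\theta\hat p=\sum_{j\ge1}\frac{\|\nabla^jp(\theta)\|_\HS^2}{j!\,m^j}.
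\]
Thus \eqref{eq:poinc} holds with $\sigma^2=6/m\le C_0k^3/n$, which is (a). \qed

\subsection{Proof of Proposition~\ref{prop:cov}}\label{app:cov}
\subsubsection{Preliminary lemmas}
\begin{lemma}\label{lem:two}
Every class satisfies $w_n(\F)\ge cR/\sqrt n$.
\end{lemma}
\begin{proof}
Choose $f\in\F$ with $\I(f)\ge R/2$. For a small $c_1\le1/2$, let $t=c_1/(\sqrt n\,\I(f))\le1$ and $f'=f-t\Pi f$. Then $|f'|\le1/2$ and $\I(f)^2-\I(f')^2\ge c_1R/(2\sqrt n)$. The divergence between $2n$ binary observations from $f$ and from $f'$ is at most $2n\cdot\frac43\|f-f'\|^2=\frac83c_1^2$. If a valid $L$ had half-width below $c_1R/(2\sqrt n)$, the event $\{L>\I(f')\}$ would have probability at least $1-\alpha$ under $f$ and at most $\alpha$ under $f'$. For small $c_1$ this contradicts Pinsker's inequality.
\end{proof}

\begin{lemma}[Weights]\label{lem:weights}
Let $s_0=1/(2k^4)$. There are continuously differentiable $x_1,\dots,x_k:[0,s_0]\to(0,1)$ such that $\sum_ix_i(s)^j$ is constant for $j\in\{1,3,4,\dots,k\}$,
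\[
\sum_ix_i(s)^2=\sum_ix_i(0)^2-s,\qquad\text{and}\qquad\sum_i\int_0^{s_0}|x_i'(s)|\,ds\le k .
\]
\end{lemma}
\begin{proof}
Let $Q_0$ be the Chebyshev polynomial of degree $k$ for $[0,1]$, with supremum norm $1$ there. Let $Q_s$ be the polynomial part of the Laurent series $Q_0(x)\exp\{s/(2x^2)\}$. By Taylor's theorem and Markov's inequality for derivatives of polynomials, the polynomial part of $Q_0(x)/x^j$ is bounded on $[0,1]$ by $\sup|Q_0^{(j)}|/j!\le(2k^2)^j/j!$. So for $s\le s_0$,
\[
\sup_{[0,1]}|Q_s-Q_0|\le\sum_{l\ge1}\frac{(2sk^4)^l}{l!\,(2l)!}<1 .
\]
Hence $Q_s$ alternates in sign at the $k+1$ extremal points of $Q_0$. It therefore has $k$ simple roots $x_i(s)\in(0,1)$, which depend smoothly on $s$.

As $x\to\infty$, we have $\log\{Q_s(x)/Q_0(x)\}=s/(2x^2)+O(x^{-k-1})$. The left side equals $-\sum_{j\ge1}x^{-j}j^{-1}\sum_i\{x_i(s)^j-x_i(0)^j\}$, which gives the claims about power sums. Finally, if $Q_0(x)\ne0$, then $s\mapsto Q_s(x)$ is a nonzero polynomial of degree at most $k$. So almost every level $x$ is visited by the roots at most $k$ times in total. The area formula gives the last claim.
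\end{proof}

Let $N$ be an integer with $n\le N\le Cn\log n$, and let $\psi\in[0,1]$ be a statistic of $N$ binary observations. For every $\theta\in L_2(P_W)$ define the polynomial
\[
\phi(\theta)=\E_0\Big[\psi\prod_{i=1}^N\{1+Y_i\theta(W_i)\}\Big].
\]
It equals $\E_\theta\psi$ when $|\theta|\le1$. Let $[\theta]$ denote $\theta$ clipped to $[-3/4,3/4]$. Call a centered Gaussian vector $G$ in a finite-dimensional subspace of $L_2(P_W)$ \emph{small} if
\[
\|\mathrm{Cov}\,G\|_\op\le\frac1{100N}\qquad\text{and}\qquad\Var G(w)\le\frac1{128\log n}\quad\text{for almost every }w.
\]

\begin{lemma}[Smoothness]\label{lem:smooth}
Let $n\ge C$ and $\theta=u+G$, where $|u|\le1/2$ and $G$ is small. With derivatives taken along any finite-dimensional subspace,
\[
\E\|\nabla^j\phi(\theta)\|_\HS^2\le6\,j!\,(6N)^j,\qquad
\E|\phi(\theta)-\phi([\theta])|\le\frac1n,\qquad
\E|\I(\theta)^2-\I([\theta])^2|\le\frac1n .
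\]
\end{lemma}
\begin{proof}
First let $|\theta_0|\le3/4$, and put $s_v(O)=Yv(W)/\{1+Y\theta_0(W)\}$. Then $\E_{\theta_0}s_v=0$, $\E_{\theta_0}s_v^2\le3\|v\|^2$, and
\begin{equation}\label{eq:tilt}
\phi(\theta_0+v)=\E_{\theta_0}\Big[\psi\prod_i\{1+s_v(O_i)\}\Big].
\end{equation}
For a symmetric $j$-tensor $V$, it follows that $\ip{\nabla^j\phi(\theta_0)}V$ is the expectation of $\psi$ times $j!\sum_{i_1<\dots<i_j}(s^{\otimes j}V)(O_{i_1},\dots,O_{i_j})$. The summands are orthogonal, and each has second moment at most $3^j\|V\|_\HS^2$. Hence $\|\nabla^j\phi(\theta_0)\|_\HS^2\le j!\,(3N)^j$.

Now let $\zeta=\|\theta-[\theta]\|$. Expand around $[\theta]$, and use $(j+l)!\le2^{j+l}j!\,l!$ and Cauchy--Schwarz:
\[
\|\nabla^j\phi(\theta)\|_\HS\le\sqrt{j!\,(6N)^j}\sum_{l\ge0}\frac{(6N\zeta^2)^{l/2}}{\sqrt{l!}}\le\sqrt{2\,j!\,(6N)^j}\;e^{6N\zeta^2}.
\]
By \eqref{eq:tilt}, $|\phi(\theta)-\phi([\theta])|^2\le e^{3N\zeta^2}-1\le3N\zeta^2e^{3N\zeta^2}$. Also $|\I(\theta)^2-\I([\theta])^2|\le2\zeta+\zeta^2$. All three claims follow once we show that $\E\zeta^2\le n^{-4}$ and $\E e^{12N\zeta^2}\le3$.

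We have $\zeta\le\bar\zeta:=\|(|G|-1/4)_+\|$. A centered normal variable $g$ of variance $v\le1$ satisfies $\E(|g|-1/4)_+^2\le e^{-1/(32v)}$, so $\E\bar\zeta^2\le n^{-4}$. As $\bar\zeta$ is a $1$-Lipschitz function of $G$, Gaussian concentration gives $\PP(\bar\zeta\ge n^{-2}+t)\le e^{-50Nt^2}$. Therefore
\[
\E e^{12N\bar\zeta^2}\le e^{24Nn^{-4}}\,\E e^{24N(\bar\zeta-n^{-2})_+^2}\le2e^{24Nn^{-4}}\le3.\qedhere
\]
\end{proof}

\subsubsection{Averages of a Poincar\'e prior imitate Gaussian noise}
Let $\nu$ be as in Proposition~\ref{prop:cov}. Write $\Sigma=\Sigma_\nu$ and $\sigma=\sigma_n$, and set
\[
\gamma^2=\frac1{48kN\sigma^2}\le k^{-4},\qquad\varepsilon=s_0\gamma^2=\frac1{96k^5N\sigma^2}\ge\frac c{\log^9n},\qquad g_i(s)=\gamma x_i(s).
\]
Fix $f_0$ in the support of $\nu$. Draw $\theta_1,\dots,\theta_k\sim\nu$ and $G\sim\mathcal N(0,\Sigma)$ independently, and define
\[
u_s=f_0+\sum_{i=1}^kg_i(s)(\theta_i-f_0)\in\F^{(k+1)},\qquad\vartheta_s=u_s+\gamma\sqrt s\,G,\qquad0\le s\le s_0 .
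\]
By Lemma~\ref{lem:weights}, the mean and covariance of $\vartheta_s$ do not depend on $s$. In particular,
\begin{equation}\label{eq:same}
\E\I(\vartheta_{s_0})^2=\E\I(\vartheta_0)^2 .
\end{equation}
Linear polynomials in \eqref{eq:poinc} give $\|\Sigma\|_\op\le\sigma^2$. Also $\Var G(w)=\Var_\nu\theta(w)\le1/4$. So $\gamma\sqrt s\,G$ is small for $n\ge C$.

\begin{lemma}\label{lem:mimic}
For $n\ge C$ and every $\psi\in[0,1]$, we have $|\E\phi(\vartheta_{s_0})-\E\phi(\vartheta_0)|\le1/n$.
\end{lemma}
\begin{proof}
Work in the span $E$ of the support of $\nu$. Let $\xi=\theta-\E\theta$ for $\theta\sim\nu$, so that $\|\xi\|\le1$, and define $\xi_i$ likewise. Since $\sum_ig_i'=0$,
\begin{equation}\label{eq:deriv}
\frac d{ds}\E\phi(\vartheta_s)=\sum_ig_i'\,\E\ip{\xi_i}{\nabla\phi(\vartheta_s)}+\frac{\gamma^2}2\,\E\ip\Sigma{\nabla^2\phi(\vartheta_s)}.
\end{equation}

Let $q:E\to E$ be a polynomial map. There is a unique polynomial map $q_0$ of degree less than $k$ with $\E\nabla^j(q-q_0)(\xi)=0$ for $0\le j<k$; it is found by solving from the top degree down. It depends linearly on the tensors $\E\nabla^jq(\xi)$, $j<k$. Hence
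\[
\E\ip\xi{q(\xi)}=\sum_{j<k}K_j\big(\E\nabla^jq(\xi)\big)+\E\ip\xi{(q-q_0)(\xi)}
\]
for linear functionals $K_j$ that do not depend on $q$. Constant and linear maps $q$ show that $K_0=0$ and $K_1=\ip\Sigma\cdot$.

To bound the last term, put $a_j=\E\|\nabla^j(q-q_0)(\xi)\|_\HS^2$. For $j<k$, applying \eqref{eq:poinc} to each coordinate gives $a_j\le\sum_{i\ge1}\sigma^{2i}a_{j+i}/i!$. Start from $a_0$ and iterate until the index reaches some $l\ge k$. This takes at most $k$ steps, so the coefficient of $a_l$ is at most
\[
\sigma^{2l}\sum_{i_1+\dots+i_k=l}\frac1{i_1!\cdots i_k!}=\frac{(k\sigma^2)^l}{l!},
\]
where the sum is over nonnegative integers. As $\nabla^lq_0=0$ for $l\ge k$, we get
\[
|\E\ip\xi{(q-q_0)(\xi)}|^2\le a_0\le\sum_{l\ge k}\frac{(k\sigma^2)^l}{l!}\,\E\|\nabla^lq(\xi)\|_\HS^2 .
\]

Apply this to $\nabla\phi(\vartheta_s)$ as a function of $\xi_i$, and then average over the other variables:
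\[
\E\ip{\xi_i}{\nabla\phi(\vartheta_s)}=\sum_{j=1}^{k-1}g_i^j\,K_j\big(\E\nabla^{j+1}\phi(\vartheta_s)\big)+\mathrm{err}_i .
\]
By Lemma~\ref{lem:smooth} and $6kN\sigma^2\gamma^2=1/8$,
\[
\mathrm{err}_i^2\le\sum_{l\ge k}\frac{(k\sigma^2\gamma^2)^l}{l!}\,6(l+1)!\,(6N)^{l+1}=36N\sum_{l\ge k}(l+1)8^{-l}\le48N4^{-k}.
\]
The factors $K_j(\E\nabla^{j+1}\phi(\vartheta_s))$ do not depend on $i$. By Lemma~\ref{lem:weights}, $\sum_ig_i'g_i^j$ equals $-\gamma^2/2$ for $j=1$ and vanishes for $2\le j<k$. So everything in \eqref{eq:deriv} cancels except $\sum_ig_i'\,\mathrm{err}_i$. Its integral over $[0,s_0]$ is at most $\gamma k\cdot7\sqrt N\,2^{-k}\le1/n$ in absolute value.
\end{proof}

\subsubsection{Completion of the proof}
The classes $\F$ and $\F^{(k+1)}$ have the same $R$. Put $\delta=2w+R/\sqrt n$. By Lemma~\ref{lem:two}, $1/n\le\delta\le Cw$. Take a valid bound with half-width $\delta$ on $\F^{(k+1)}$. Let $\bar L$ be the median of an odd number, of order $\log n$, of independent copies of it, truncated at $1$. It uses $N\le Cn\log n$ observations. By Hoeffding's inequality, the number of copies can be chosen so that
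\begin{equation}\label{eq:boost}
\PP_\theta(\bar L>\I(\theta))\le\frac1n\quad\text{if }|\theta|\le1,\qquad
\PP_\theta(\bar L^2<\I(\theta)^2-\delta)\le\frac1n\quad\text{if }\theta\in\F^{(k+1)}.
\end{equation}
Any auxiliary randomness is averaged out when we form $\psi$ below.

\paragraph{Step 1: $\bar L$ is accurate under a Gaussian prior.}
Draw the data from $[\vartheta_{s_0}]$ and let $\Delta=\I([\vartheta_{s_0}])^2-\bar L^2$. Apply Lemmas~\ref{lem:smooth} and~\ref{lem:mimic} with $\psi=\bar L^2$. Since $\vartheta_0\in\F^{(k+1)}$, they combine with \eqref{eq:boost} and \eqref{eq:same} to give
\[
\E\bar L^2\ge\E\I(\vartheta_0)^2-\delta-3/n,\qquad\E\I([\vartheta_{s_0}])^2\le\E\I(\vartheta_0)^2+1/n .
\]
So $\E\Delta\le\delta+4/n$. The first part of \eqref{eq:boost} gives $\E\Delta_-\le1/n$, and hence $\E\Delta_+\le6\delta$. Fix a value $u\in\F^{(k+1)}$ of $u_{s_0}$ for which $\E[\Delta_+\mid u_{s_0}=u]\le6\delta$. The data now come from $[u+\sqrt\varepsilon\,G]$.

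\paragraph{Step 2: a nearby Gaussian prior with less importance.}
Let $\tau=\tau_\lambda(\Sigma)$, which we may assume positive. Put $D=\lambda(\Sigma+\lambda)^{-1}$ and $B=D\Sigma$, so that $\tau=\tr(\Pi B)$. Define
\[
G'=G-\eta\,\Pi DG,\qquad\eta=\min\Big\{1,\frac1{100\,\varepsilon N\sqrt{\lambda\tau}}\Big\}.
\]
The covariance of $G'$ is $\Sigma'=\Sigma-\eta(\Pi B+B\Pi)+\eta^2\Pi DB\Pi$. We have $0\preceq DB\preceq B\preceq\lambda$, so $\|B\Pi\|_\HS^2\le\lambda\tau$. It follows that
\begin{equation}\label{eq:move}
\|\Sigma-\Sigma'\|_\HS\le3\eta\sqrt{\lambda\tau},\qquad\tr\big(\Pi(\Sigma-\Sigma')\big)\ge\eta\tau .
\end{equation}
Since $D\Sigma D\preceq\Sigma$, the pointwise standard deviation of $DG$ is at most $1/2$. By Minkowski's inequality, that of $\Pi DG$ is at most $1$. Thus $\Var G'(w)\le9/4$. Also $\|\Sigma'\|_\op\le4\sigma^2$. So for $n\ge C$, the centered Gaussian with covariance $\varepsilon\{(1-t)\Sigma+t\Sigma'\}$ is small for every $t\in[0,1]$.

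Along this path, the derivative in $t$ of the expectation of $\phi$ is $\frac\varepsilon2\E\ip{\Sigma'-\Sigma}{\nabla^2\phi}$. Lemma~\ref{lem:smooth} gives $\E\|\nabla^2\phi\|_\HS\le21N$. Hence, for every $\psi\in[0,1]$,
\begin{equation}\label{eq:close}
\big|\E\phi([u+\sqrt\varepsilon\,G])-\E\phi([u+\sqrt\varepsilon\,G'])\big|\le32\,\varepsilon N\eta\sqrt{\lambda\tau}+\frac2n<\frac12 .
\end{equation}

\paragraph{Step 3: comparison.}
Let $m$ and $m'$ be the means of $\I(u+\sqrt\varepsilon\,G)^2$ and $\I(u+\sqrt\varepsilon\,G')^2$. By \eqref{eq:move}, $m-m'\ge\varepsilon\eta\tau$. The corresponding variances are $4\ip{\Pi u}{\Xi\,\Pi u}+2\|\Pi\,\Xi\,\Pi\|_\HS^2$ with $\Xi=\varepsilon\Sigma$ and $\Xi=\varepsilon\Sigma'$. Since $\I(u)\le R$ and $\tr(\Pi\,\Xi)\le R^2$, each is at most $6R^2\|\Xi\|_\op\le\delta^2$. By Lemma~\ref{lem:smooth}, the squared gaps of the two clipped functions are therefore within $2\delta$ of $m$ and $m'$ in mean absolute deviation.

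Under the first prior, Step 1 now gives $\E(m-\bar L^2)_+\le8\delta$. Under the second, \eqref{eq:boost} gives $\E(\bar L^2-m')_+\le3\delta$. Suppose $m-m'\ge44\delta$. By Markov's inequality, the event $\{\bar L^2>m-32\delta\}$ then has probability at least $3/4$ under the first prior and at most $1/4$ under the second. This contradicts \eqref{eq:close}. Hence $\varepsilon\eta\tau<44\delta$, that is,
\[
\tau\le\max\big\{44\delta/\varepsilon,\ \lambda(4400N\delta)^2\big\}.
\]
Substituting $\delta\le Cw$, $1/\varepsilon\le C\log^9n$ and $N\le Cn\log n$ proves the proposition. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:any}}\label{app:main}
\begin{lemma}\label{lem:learn}
Let $\F$ be any class, $n\ge C$ and $\lambda>0$. Let $\Lambda_\lambda$ be the supremum of $\tau_\lambda(\Sigma_\nu)$ over $\sigma_n$-Poincar\'e priors on $\F$. Then
\[
r_n(\F)\le2(\Lambda_\lambda+\lambda+1/n)+1/(\lambda n^2).
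\]
\end{lemma}
\begin{proof}
Consider the loss $\mathcal L(\theta,A)=\|\Pi\theta-A\theta\|^2+\lambda\|A\|_\HS^2$. Let $\rho$ be a prior on $\F$, with second moment operator $\Omega=\E_\rho[\theta\otimes\theta]$. The minimizer of $\E_\rho\mathcal L$ over Hilbert--Schmidt operators is $\Pi\Omega(\Omega+\lambda)^{-1}$, which is a smoother, and the minimum is $v(\rho)=\tau_\lambda(\Omega)$. The difference
\[
\lambda\Omega(\Omega+\lambda)^{-1}-\lambda\Sigma_\rho(\Sigma_\rho+\lambda)^{-1}=\lambda^2\{(\Sigma_\rho+\lambda)^{-1}-(\Omega+\lambda)^{-1}\}
\]
is positive semidefinite, of rank at most one and of norm at most $\lambda$. So
\begin{equation}\label{eq:ridge}
\tau_\lambda(\Sigma_\rho)\le v(\rho)\le\tau_\lambda(\Sigma_\rho)+\lambda .
\end{equation}
For every smoother, $\|\Pi\theta-A\theta\|^2\in[0,1]$. Hence $v$ is $1$-Lipschitz in total variation.

Given a prior $\pi$ on $\F$, take $T$ and $S$ from Proposition~\ref{prop:pin}, and output the minimizer for $\pi_T$. By Pinsker's inequality and \eqref{eq:ridge}, the Bayes risk is
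\[
\E v(\pi_T)\le\E v(\pi_{T,S})+1/n\le\Lambda_\lambda+\lambda+1/n=:\bar\Lambda .
\]
The loss and the set of smoothers are convex, so the randomization in $T$ can be averaged out.

Now regard a learner as a square-integrable map, under $\E_0$, from $n$ binary observations to Hilbert--Schmidt operators. Learners form a closed convex subset of a Hilbert space. The likelihoods lie between $2^{-n}$ and $(3/2)^n$. So for each $\theta\in\F$ the risk is convex, continuous and coercive, and the set of learners with risk at most $2\bar\Lambda$ at $\theta$ is weakly compact. By the minimax theorem for a finite parameter set, any finitely many of these sets intersect. Hence one learner has risk at most $2\bar\Lambda$ on all of $\F$.

For general $P\in\mathcal P(\F)$, first replace each $Y_i$ by a random sign with conditional mean $Y_i$. Finally use $\|A\|_\HS/n\le\lambda\|A\|_\HS^2+1/(\lambda n^2)$.
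\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
Take a learner whose risk in \eqref{eq:r} is at most $r_n(\F)+1/n$, and run Algorithm~\ref{alg} at level $\alpha/2$. By Theorem~\ref{thm:valid}, Markov's inequality and $1/n\le R/\sqrt n$, the result is valid and has half-width $C\{r_n(\F)+R/\sqrt n\}$. This is the first inequality.

For the second, let $w=w_n(\F^{(k+1)})$. Lemma~\ref{lem:two} gives $w\ge cR/\sqrt n\ge c/n$. If $n\ge C$, take $\lambda=1/(n^2w)\le Cw$. Proposition~\ref{prop:cov} gives $\Lambda_\lambda\le Cw\log^9n$, and Lemma~\ref{lem:learn} finishes the proof. For bounded $n$, use $r_n(\F)\le R^2\le Cw$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Now $\F^{(k+1)}=\F$, so only the comparisons with $\omega_n$ remain. For bounded $n$, all three numbers lie between $cR$ and $CR$, since $w_n,r_n,\omega_n\le R^2$. Let $n\ge C$. Every $n^{-1/2}$-Poincar\'e prior is $\sigma_n$-Poincar\'e, so the preceding choice of $\lambda$ gives $\omega_n(\F)\le Cw_n(\F)\log^9n$.

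Conversely, let $\nu$ be a $\sigma_n$-Poincar\'e prior on $\F$. Shrink it toward one of its support points by the factor $t=1/(\sigma_n\sqrt n)\le1$. The result is an $n^{-1/2}$-Poincar\'e prior on $\F$ with covariance $t^2\Sigma_\nu$, and $\tau_\lambda(t^2\Sigma_\nu)\ge t^2\tau_\lambda(\Sigma_\nu)$. So $\Lambda_\lambda$ is at most $C_0k^3$ times the supremum in \eqref{eq:omega}. As $\Lambda_\lambda$ is nondecreasing in $\lambda$, Lemma~\ref{lem:learn} applied at $\min\{\lambda,1/n\}$ gives $r_n(\F)\le C\{\omega_n(\F)\log^3n+1/n\}$. Altogether,
\[
w_n\le C\Big(r_n+\frac R{\sqrt n}\Big)\le C\log^3n\,\Big(\omega_n+\frac R{\sqrt n}\Big),\qquad
\max\{r_n,\omega_n\}+\frac R{\sqrt n}\le Cw_n\log^9n .
\]
These imply all six comparisons.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mono}}\label{app:mono}
We may assume $n\ge C$. Write $\delta=\delta_n$, and note that $n^{-7/15}\le\delta\le n^{-1/d}$. Let $\mathcal Q_M$ be the partition of $[0,1)^d$ into half-open cubes of side $1/M$. It splits into at most $dM^{d-1}$ chains in the direction $(1,\dots,1)$. Along each chain the oscillations of a function $f\in\F_{\rm mon}$ sum to at most $1$, so
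\begin{equation}\label{eq:osc}
\sum_{Q\in\mathcal Q_M}\osc_Qf\le dM^{d-1}.
\end{equation}

\paragraph{Upper bound.}
For dyadic $M$, the $2^d-1$ Haar wavelets of a cube $Q\in\mathcal Q_M$ carry energy at most $M^{-d}(\osc_Qf)^2$. We select cubes, let $V$ be the span of their wavelets and the constants, and take $\hat A$ to be $\Pi$ times the projection onto $V$. The squared bias is then at most the omitted energy, and $\|\hat A\|_\HS^2\le\dim V$.

Select nothing at scales $M>1/\delta$. By \eqref{eq:osc}, this omits energy at most $2d\delta$. For each dyadic $M\le1/\delta$, put $a=M\delta$. Let $K$ be the largest power of two with $K^d\le na^2/(C_1\log n)$, where $C_1$ is a large constant. If $K\ge M$, select all of $\mathcal Q_M$, which has at most $n\le n^2\delta^2$ cubes.

Otherwise, estimate the average of $\mus$ on each $Q\in\mathcal Q_K$ by $K^dn^{-1}\sum_iY_i1\{W_i\in Q\}$. Flag $Q$ if it touches the boundary, or if the estimate on its upper diagonal neighbor exceeds that on its lower diagonal neighbor by more than $a$. Select the cubes of $\mathcal Q_M$ that lie inside flagged cubes.

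By Bernstein's inequality, with probability at least $1-n^{-2}$ all estimates at all scales have error at most $a/4$. On that event an unflagged cube has oscillation at most $3a/2$. By \eqref{eq:osc}, the energy omitted at scale $M$ is then at most $3ad/(2M)=3d\delta/2$. For a flagged interior cube, the true averages of the two neighbors differ by more than $a/2$, and these differences sum to at most $2$ along a chain. So at most $6dK^{d-1}/a$ cubes are flagged. The number selected is at most
\[
\frac{6dM^d}{aK}\le Ca^{d-1-2/d}\,\delta^{-d}\Big(\frac{\log n}n\Big)^{1/d}\le Cn^2\delta^2\log n,
\]
because $\delta^{d+2}=n^{-2-1/d}$. Summing over $O(\log n)$ scales, the loss in \eqref{eq:r} is at most $C\delta\log n$. Off the event it is at most $C$, since $\dim V\le C\delta^{-d}\le Cn^2$. Theorem~\ref{thm:main} gives the upper bound.

\paragraph{Lower bound.}
Let $K\ge1$ and $m\ge1$ be integers with $M=Km\ge2$. Index $\mathcal Q_K$ by $\{0,\dots,K-1\}^d$. Call the cubes with index sum $K-1$ \emph{blocks}; there are at least $cK^{d-1}$ of them. Set $\theta=-1/2$ on cubes with a smaller index sum and $\theta=1/2$ on cubes with a larger one.

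Independently in each block, index its subcubes from $\mathcal Q_M$ by $\{0,\dots,m-1\}^d$, and draw a level uniformly from $\{0,\dots,m-1\}$. Set $\theta=-1/2$ on subcubes whose index sum is below the level and $\theta=1/2$ on those above it. On subcubes at the level, use independent uniform values $\pm1/2$. This defines a prior $\nu$ on $\F_{\rm mon}$.

We claim that $\nu$ is $K^{-d/2}$-Poincar\'e. Resampling a block $Q$ changes $\theta$ by a function $\Delta_Q$ supported on $Q$, with $\|\Delta_Q\|^2\le K^{-d}$. Let $\nabla_Q$ differentiate along the span of the possible values of $\Delta_Q$. Taylor's formula and Cauchy--Schwarz give
\[
\{p(\theta+\Delta_Q)-p(\theta)\}^2\le(e-1)\sum_{j\ge1}\frac{K^{-dj}}{j!}\|\nabla_Q^jp(\theta)\|_\HS^2 .
\]
The spans for different blocks are orthogonal, so $\sum_Q\|\nabla_Q^jp\|_\HS^2\le\|\nabla^jp\|_\HS^2$. The Efron--Stein inequality and $(e-1)/2<1$ prove the claim.

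Let $e_Q$ be the normalized indicator of a subcube $Q$, so that $\|\Pi e_Q\|^2=1-1/M$. Conditioning on the levels shows that
\[
\Sigma_\nu\succeq\lambda\sum_Qe_Q\otimes e_Q,\qquad\lambda=\frac1{4mM^d}=\frac K{4M^{d+1}},
\]
where the sum is over subcubes of blocks with index sum less than $m$. There are at least $cM^d/K$ of these. Since $x\mapsto x/(x+\lambda)$ is operator monotone,
\begin{equation}\label{eq:monotau}
\tau_\lambda(\Sigma_\nu)\ge c\lambda M^d/K\ge c/M .
\end{equation}
Take $K=\lceil n^{1/d}\rceil$ and $m=\lceil1/(\delta K)\rceil$. Then $\nu$ is $\sigma_n$-Poincar\'e, $M$ is of order $1/\delta$, and $\lambda n^2\le C/\delta$. With $w=w_n(\F_{\rm mon})$, Proposition~\ref{prop:cov} gives
\[
\delta\le C\big(w\log^9n+\delta^{-1}w^2\log^2n\big),
\]
so $w\ge c\delta/\log^9n$.

\paragraph{Restricted smoothers.}
For a fixed smoother $A$, use the same prior with $K=1$. By \eqref{eq:ridge} and \eqref{eq:monotau},
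\[
\sup_{f\in\F_{\rm mon}}\|\Pi f-Af\|^2+\frac{\|A\|_\HS^2}{4M^{d+1}}\ge\frac cM .
\]
So either the squared bias is at least $c/M$ for some $f$, or $\|A\|_\HS\ge cM^{d/2}$. Taking $M=\lceil n^{2/(d+2)}\rceil$ gives the claim.

Finally, let a learned smoother have range spanned by a unit vector $\hat v$. With $n$ further observations, $\hat v\cdot n^{-1}\sum_iY_i\hat v(W_i)$ estimates $\Pi\mus$ with mean squared error at most $\E\|\Pi\mus-\hat A\mus\|^2+1/n$. Take $K=\lceil n^{1/d}\rceil$, and consider the functions above modified to equal a constant $\pm1/2$ on each block. A line parallel to the first axis meets at most one block. So the functions $\Pi1_Q$, for blocks $Q$, are orthogonal, with squared norms at least $K^{-d}/2$. Changing one sign changes the law of $2n$ binary observations by a bounded divergence. By Assouad's lemma, every estimator of $\Pi\mus$ has worst-case mean squared error at least $c/K$. Hence the worst-case expected squared bias is at least $cn^{-1/d}$. \qed

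\end{document}
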